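\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\title{Topological classification of 4-manifolds with trisection genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K40, 11E39}
\keywords{4-manifold, trisection, infinite cyclic fundamental group, hermitian form}

\begin{document}

\begin{abstract}
We classify up to homeomorphism the closed oriented 4-manifolds that admit a trisection of genus 3.
The list is the one conjectured by Meier in the smooth category.
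The main step is a proof of the conjecture of Friedl, Hambleton, Melvin, and Teichner that every indefinite nonsingular hermitian form over $\ZZ[t,t^{-1}]$ is extended from $\ZZ$.
It follows that every closed oriented smooth 4-manifold with infinite cyclic fundamental group splits off $S^1\times S^3$ topologically.
We also show that non-extended definite forms exist in every rank at least 2.
\end{abstract}
\maketitle

\section{Introduction}

One way to organize smooth $4$-manifolds is to list them in order of increasing complexity.
Gay and Kirby~\cite{GK} proved that every closed oriented smooth $4$-manifold has a trisection, and the genus of the central surface provides such an order.

The first steps of this list are known.
Closed $4$-manifolds with trisections of genus at most $2$ were determined in \cite{GK} and \cite{MZ}, and Takahashi~\cite{Tak} solved the corresponding problem for knot traces.
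As noted in \cite{Tak}, the closed case is open in genus $3$.
Meier~\cite{Mei} found an infinite family of examples in that genus and conjectured that, apart from connected sums of manifolds of smaller genus, there are no others.
Aranda and Zupan~\cite{AZ} confirmed this for weakly reducible trisections.

Our first result proves Meier's conjecture up to homeomorphism, with no hypothesis on the trisection.
For $n\geq2$, let $S_n$ and $S_n'$ be the two manifolds obtained from $S^1\times S^3$ by surgery on a loop representing $n\in\ZZ=\pi_1(S^1\times S^3)$.
Here $S_n$ is the spun lens space, and $S_n'$ is obtained from the other framing.

\begin{restatable}{theorem}{maingenus}\label{thm:genus3}
If a closed smooth $4$-manifold $X$ admits a trisection of genus at most $3$, then $X$ is homeomorphic to one of the following.
\begin{itemize}
\item A connected sum, possibly empty, of copies of $S^1\times S^3$, $\CP$, $-\CP$, and $S^2\times S^2$ with $b_1+b_2\leq3$.
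\item $S_n$ or $S_n'$ for some $n\geq2$.
\end{itemize}
Conversely, each of these manifolds admits a trisection of genus at most $3$.
\end{restatable}

We do not prove the smooth conjecture.
Theorem~\ref{thm:genus3} reduces it to the statement that no exotic copy of a listed manifold has a trisection of genus $3$.

Known classification theorems give Theorem~\ref{thm:genus3} directly unless $\pi_1(X)\cong\ZZ$.
We handle that case without any restriction on the genus.
Say that a closed $4$-manifold \textit{splits} if it is homeomorphic to $Z\#(S^1\times S^3)$ for some simply connected topological $4$-manifold $Z$.

\begin{restatable}{theorem}{mainsplit}\label{thm:split}
Let $X$ be a closed topological $4$-manifold with $\pi_1(X)\cong\ZZ$.
If $X$ is smoothable, or if its intersection form is indefinite, then $X$ splits.
\end{restatable}

By Freedman and Quinn~\cite{FQ}, such a manifold splits exactly when its equivariant intersection form is \textit{extended}, that is, represented by an integer matrix in some basis.
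Hambleton and Teichner~\cite{HT} proved that a form is extended if $b_2-|\sigma|\geq6$, and they found a definite form of rank $4$ that is not.
Friedl, Hambleton, Melvin, and Teichner~\cite{FHMT} showed that the corresponding manifold is not smoothable, and conjectured that indefinite forms are always extended.
The bound of \cite{HT} does not cover indefinite forms with $\min(b_2^+,b_2^-)\in\{1,2\}$.
The smallest of these, with $b_2^+=b_2^-=1$, is the one that occurs in genus $3$.
Our main algebraic result covers all of them.

\begin{restatable}{theorem}{mainindef}\label{thm:indef}
Every indefinite nonsingular hermitian form on a finitely generated free $\ZZ[t,t^{-1}]$-module is extended from $\ZZ$.
\end{restatable}

The conclusion of Theorem~\ref{thm:split} has been asserted before.
Kawauchi published geometric arguments for the indefinite case~\cite{Kaw13} and the smooth definite case~\cite{Kaw14}, as revisions of an earlier paper that was contradicted by \cite{HT}.
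To our knowledge the indefinite case has continued to be regarded as unsettled; see the discussion in \cite{CP}.
Our proof of Theorem~\ref{thm:indef} is purely algebraic and does not use these papers.
For the smooth definite case we include a short proof, whose ideas come from \cite{FHMT} and \cite{Kaw14}.
A parallel problem for $(-t)$-hermitian forms governs the unknotting of surfaces~\cite{CP}.
We recall a 2026 preprint of Conway on its low-rank cases, which we have not consulted and do not use.

Finally, we show that Theorem~\ref{thm:indef} is sharp in every rank.
Forms of rank $1$ are clearly extended, so the next theorem completes the list of ranks and signatures in which all forms are extended.

\begin{restatable}{theorem}{maindef}\label{thm:def}
For every $r\geq2$, there is a positive definite nonsingular hermitian form of rank $r$ over $\ZZ[t,t^{-1}]$ that is not extended.
\end{restatable}

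The proof of Theorem~\ref{thm:indef} is a local-to-global argument.
Section~\ref{sect:prelim} states the topological results that we use.
In Section~\ref{sect:local}, we show that every form becomes extended after localizing at a prime, by the method of Horrocks~\cite{Hor}.
In Section~\ref{sect:forms}, we treat rank $2$ directly, using the fact that the level $4$ congruence subgroup of $\SL_2(\ZZ)$ is normally generated by one matrix.
We then reduce higher ranks to rank $2$ by a patching argument in the style of Quillen~\cite{Qui}.
Section~\ref{sect:proofs} assembles the proofs of the four theorems.

\subsection*{Notation and conventions}

Manifolds are connected and oriented, and homeomorphisms preserve orientation.
For a commutative ring $A$, put $\Lambda_A=A[t,t^{-1}]$, with the $A$-linear involution $\bar t=t^{-1}$.
We write $\Lambda=\Lambda_\ZZ$ and $\Lambda_{(p)}=\Lambda_{\ZZ_{(p)}}$, where $\ZZ_{(p)}$ is the localization at the prime $p$, and we set $M_{(p)}=M\otimes\ZZ_{(p)}$.

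A \textit{form} over $\Lambda_A$ is a finitely generated free module $M$ with a nonsingular hermitian pairing $\lambda$, linear in the first variable.
In a basis, $\lambda(v,w)=vGw^*$ for an invertible matrix $G=G^*$, where $*$ is the conjugate transpose.
Setting $t=1$ gives a symmetric bilinear form $M(1)$ over $A$.
Thus $M$ is extended if and only if $M\cong M(1)\otimes_A\Lambda_A$.
For $A=\ZZ$, we call $M$ definite or indefinite according as $M(1)$ is.
A vector $v$ is \textit{unimodular} if $\lambda(v,w)=1$ for some $w$, or equivalently if $v\notin\mathfrak mM$ for every maximal ideal $\mathfrak m$.
The hyperbolic plane over $\ZZ$ is denoted by $H$.
Finitely generated projective modules over $\ZZ[x]$ and over $\Lambda$ are free~\cite{Ses,Bas}.

\section{Trisections and intersection forms}\label{sect:prelim}

A $(g;k_1,k_2,k_3)$-\textit{trisection} of a closed smooth $4$-manifold is a decomposition $X=X_1\cup X_2\cup X_3$ with the following properties.
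\begin{itemize}
\item $X_i\cong\natural^{k_i}(S^1\times D^3)$.
\item Each $X_i\cap X_j$ with $i\neq j$ is a $3$-dimensional handlebody of genus $g$.
\item $X_1\cap X_2\cap X_3$ is a closed surface of genus $g$.
\end{itemize}
We do not require $k_1=k_2=k_3$, so our results apply to either definition of the trisection genus.

\begin{lemma}[\cite{GK,MSZ}]\label{lem:tris}
If $X$ has a $(g;k_1,k_2,k_3)$-trisection, then $\chi(X)=2+g-k_1-k_2-k_3$, and $\pi_1(X)$ is generated by $k_i$ elements for each $i$.
In particular, $b_1(X)+b_2(X)\leq g$.
\end{lemma}

\begin{theorem}[{\cite[Theorem~1.2]{MSZ}}]\label{thm:MSZ}
If some $k_i\geq g-1$, then $X$ is diffeomorphic to a connected sum of copies of $S^1\times S^3$ and at most one copy of $\pm\CP$.
\end{theorem}

Let $X$ be a closed topological $4$-manifold with $\pi_1(X)\cong\ZZ$.
The second homology of its universal cover is a free $\Lambda$-module, and equivariant intersection numbers make it a form $M_X$.
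The ordinary intersection form of $X$ is $M_X(1)$.
We write $\mathrm{ks}$ for the Kirby--Siebenmann invariant.

\begin{theorem}[{\cite[Theorems~10.1 and 10.7A]{FQ}, \cite{SW}}]\label{thm:FQ}
The following hold.
\begin{enumerate}
\item Closed simply connected topological $4$-manifolds are classified by the intersection form and $\mathrm{ks}$.
Every unimodular form occurs.
An odd form occurs with both values of $\mathrm{ks}$, and an even form occurs with $\mathrm{ks}\equiv\sigma/8\pmod 2$.
\item Closed topological $4$-manifolds with $\pi_1\cong\ZZ$ are classified by $M_X$ and $\mathrm{ks}$.
Every form over $\Lambda$ occurs.
If $M_X(1)$ is even, then $\mathrm{ks}\equiv\sigma/8\pmod2$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem~C]{HK}}]\label{thm:HK}
A closed topological $4$-manifold $X$ with finite cyclic fundamental group is determined up to homeomorphism by $\pi_1(X)$, the intersection form on $H_2(X)/\mathrm{Tors}$, the invariant $\mathrm{ks}(X)$, and which of $X$ and its universal cover are spin.
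\end{theorem}

\begin{theorem}[\cite{Don}]\label{thm:Don}
If the intersection form of a closed smooth $4$-manifold, with any fundamental group, is positive definite, then it has an orthonormal basis.
\end{theorem}

\section{Forms over fields and local rings}\label{sect:local}

In this section, we show that there is no local obstruction to being extended.
No assumption on the signature is needed.

\begin{lemma}\label{lem:plane}
Let $M$ be a form over $\Lambda_A$, and let $v\in M$ be unimodular with $\lambda(v,v)=0$.
Then $M$ has an orthogonal summand of rank $2$ that is extended.
\end{lemma}

\begin{proof}
Choose $w$ with $\lambda(v,w)=1$.
Since $\lambda(w,w)$ is fixed by the involution, it equals $c+s+\bar s$ for some $c\in A$ and $s\in\Lambda_A$.
The vectors $v$ and $w-sv$ have the invertible Gram matrix $\left(\begin{smallmatrix}0&1\\1&c\end{smallmatrix}\right)$.
\end{proof}

\begin{lemma}\label{lem:field}
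Every form over $\Lambda_k$ is extended if $k$ is a field.
\end{lemma}

\begin{proof}
Let $G$ be a Gram matrix of size $r$.
By the Birkhoff--Grothendieck theorem~\cite{HM}, we can write $G=P_+DP_-$ with $P_\pm\in\GL_r(k[t^{\pm1}])$ and $D=\mathrm{diag}(t^{d_1},\dots,t^{d_r})$.
Here and below, $k[t^{+1}]=k[t]$ and $k[t^{-1}]$ are the two polynomial rings.
After replacing $G$ by $P_+^{-1}G(P_+^{-1})^*$, we have $G=DQ$ with $Q\in\GL_r(k[t^{-1}])$.
The determinant of $G$ is fixed by the involution, so $\sum d_i=0$.

If every $d_i$ is zero, then $G=G^*$ has entries in $k[t^{-1}]$, and hence in $k$.
Otherwise some $d_i$ is negative.
Then $G_{ii}$ is fixed by the involution and involves only negative powers of $t$, so $G_{ii}=0$.
We apply Lemma~\ref{lem:plane} to the $i$th basis vector.
The orthogonal complement is free because $\Lambda_k$ is a principal ideal domain, and we finish by induction on $r$.
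\end{proof}

\begin{proposition}\label{prop:local}
For every prime $p$, every form over $\Lambda_{(p)}$ is extended.
\end{proposition}

\begin{proof}
Put $A=\ZZ_{(p)}$ and $k=\ZZ/p$.
The ring $\Lambda_k$ is Euclidean, so $\GL_r(\Lambda_k)$ is generated by elementary matrices and diagonal matrices with entries $ct^j$.
All of these lift to $\GL_r(\Lambda_A)$.
By Lemma~\ref{lem:field}, we may therefore assume that the Gram matrix $G$ is constant modulo $p$.

Let $\calE$ be the vector bundle on $\mathbb P^1_A$ whose global sections are the pairs of rows $u_\pm\in A[t^{\pm1}]^r$ with $u_+G=u_-$; that is, $G$ is its transition matrix.
Its restriction $\calE_k$ to the closed fiber is trivial, so $H^1(\calE_k)=0$.
The exact sequence
\[
0\longrightarrow\calE\xrightarrow{\ p\ }\calE\longrightarrow\calE_k\longrightarrow0
\]
gives $H^1(\calE)=pH^1(\calE)$.
This $A$-module is finitely generated, so it vanishes by Nakayama's lemma.
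Hence a basis of $H^0(\calE_k)$ lifts to $r$ sections of $\calE$.
The locus where these sections are dependent is closed and misses the closed fiber.
It is empty because $\mathbb P^1_A$ is proper over the local ring $A$.

We obtain $U_\pm\in\GL_r(A[t^{\pm1}])$ with $U_+G=U_-$.
The hermitian matrix $U_+GU_+^*=U_-U_+^*$ has entries in $A[t^{-1}]$, and so it is constant.
\end{proof}

\section{Determining the forms over $\ZZ[t,t^{-1}]$}\label{sect:forms}

In this section, we pass from the local statement to the global one, first for indefinite forms and then for definite forms.

\subsection{Indefinite forms of rank two}

Put $x=t+t^{-1}$ and $\delta=t-t^{-1}$.
The fixed ring of the involution is $R=\ZZ[x]$, and $\Lambda$ is free over $R$ with basis $1,t$.
The substitution $t=\pm1$ gives $x=\pm2$.

\begin{lemma}\label{lem:level4}
Let $w_+,w_-\in\ZZ^2$ be primitive rows with $w_+\equiv w_-\pmod4$.
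Then there is a row $w(x)\in R^2$, whose entries generate the unit ideal, such that $w(\pm2)=w_\pm$.
\end{lemma}

\begin{proof}
Let $\Gamma(4)$ be the kernel of $\SL_2(\ZZ)\to\SL_2(\ZZ/4)$.
After a change of basis, $w_+=(1,0)$.
Complete $w_-$ to a matrix $B\in\SL_2(\ZZ)$ with first row $w_-$.
Subtracting a multiple of the first row from the second, we may assume that $B\in\Gamma(4)$.
Note that $w_+B=w_-$.

Write $T(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$.
The quotient of $\mathrm{PSL}_2(\ZZ)$ by the normal closure of $T(4)$ is the $(2,3,4)$ triangle group.
It has order $24$, which is also the order of $\SL_2(\ZZ/4)/\{\pm I\}$.
Since $-I\notin\Gamma(4)$, it follows that $\Gamma(4)$ is the normal closure of $T(4)$ in $\SL_2(\ZZ)$.
Thus $B=\prod_iB_iT(4\epsilon_i)B_i^{-1}$ with $B_i\in\SL_2(\ZZ)$ and $\epsilon_i=\pm1$.
The row
\[
w(x)=w_+\prod_iB_i\,T\bigl((2-x)\epsilon_i\bigr)\,B_i^{-1}
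\]
has the required properties.
\end{proof}

\begin{proposition}\label{prop:rank2}
Every indefinite form of rank $2$ over $\Lambda$ is extended.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:plane}, it suffices to find a unimodular vector $z$ with $\lambda(z,z)=0$.
Let $M=\Lambda^2$ have Gram matrix $\left(\begin{smallmatrix}a&b\\\bar b&c\end{smallmatrix}\right)$.
Its determinant is a unit fixed by the involution and is negative at $t=1$, so $ac-b\bar b=-1$.

\textit{Step 1: an antilinear involution.}
Define
\[
\omega(v,w)=v_1w_2-v_2w_1,\qquad
Jw=\bigl(-\bar b\bar w_1-c\bar w_2,\ a\bar w_1+b\bar w_2\bigr).
\]
Then $J$ is antilinear, $\lambda(v,w)=\omega(v,Jw)$, and $J^2=(b\bar b-ac)\,\mathrm{id}=\mathrm{id}$.
For $\epsilon=\pm1$, the map $J$ induces a linear involution $J_\epsilon$ of $M/(t-\epsilon)M=\ZZ^2$, and the formula shows that $J_\epsilon$ has trace $0$.

The lattice $M(1)$ is $H$ or $\langle1\rangle\oplus\langle-1\rangle$, and both contain a primitive isotropic vector.
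By Proposition~\ref{prop:local}, $M_{(2)}$ contains a unimodular vector $z_0$ with $\omega(z_0,Jz_0)=\lambda(z_0,z_0)=0$.
Hence $Jz_0=uz_0$ for some $u\in\Lambda_{(2)}$.
From $J^2=\mathrm{id}$ we get $u\bar u=1$, so $u=\pm t^j$.
We replace $(\omega,J)$ by $(u\omega,u^{-1}J)$.
This preserves all the properties above, and now $Jz_0=z_0$.
After multiplying by an odd integer, we may assume that $z_0\in M$.

\textit{Step 2: the fixed module.}
Let $F=\{v\in M\mid Jv=v\}$.
For $v,w\in F$, we have
\begin{equation}\label{eq:skew}
\lambda(v,v)=\omega(v,v)=0,\qquad
\omega(v,w)=\overline{\lambda(w,v)}=-\overline{\omega(v,w)}.
\end{equation}
For every $m\in M$, the identity
\begin{equation}\label{eq:descent}
\delta m=(tm+J(tm))-t^{-1}(m+Jm)
\end{equation}
shows that $\delta M\subset\Lambda F$.

The $R$-module $F$ is the kernel of an endomorphism of $M\cong R^4$.
Since $R$ has global dimension $2$, the module $F$ is projective, and hence free.
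Its rank is at least $2$ by \eqref{eq:descent}.
It is at most $2$ because $J=-\mathrm{id}$ on $\delta F$, so that $F\cap\delta F=0$.

Let $C$ be the $2\times2$ matrix over $\Lambda$ whose rows are an $R$-basis of $F$.
By \eqref{eq:descent}, $C$ is invertible modulo every maximal ideal that does not contain $\delta$.
By \eqref{eq:skew}, the integer matrices $C(1)$ and $C(-1)$ have determinant zero.

We claim that $C(\epsilon)$ is nonzero modulo every prime $p$.
For $p=2$, this holds because $z_0\in F$ is unimodular in $M_{(2)}$.
For odd $p$, we have $J_\epsilon\not\equiv-\mathrm{id}\pmod p$ because $J_\epsilon$ has trace $0$.
So some $m+Jm\in F$ is nonzero modulo $(p,t-\epsilon)$, and the claim follows.
Consequently
\[
C(\pm1)=\varphi_\pm\,y_\pm
\]
for primitive integer columns $\varphi_\pm$ and primitive integer rows $y_\pm$.
Since $C(1)\equiv C(-1)\pmod2$, we have $\varphi_+\equiv\varphi_-\pmod2$.

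\textit{Step 3: a unimodular vector in $F$.}
Choose integer rows $w_+$ and $w'$ with $w_+\varphi_+=w'\varphi_-=1$.
The number $w_+\varphi_-$ is odd, so it equals $\eta+4j$ with $\eta=\pm1$ and $j\in\ZZ$.
Put $w_-=w_+-4jw'$.
Then $w_-\varphi_-=\eta$, so both $w_+$ and $w_-$ are primitive.

Let $w(x)$ be given by Lemma~\ref{lem:level4}, and put $z=w(x)C\in F$.
The rows $z(1)=y_+$ and $z(-1)=\eta y_-$ are primitive.
Hence $z$ is nonzero modulo every maximal ideal containing $\delta=t^{-1}(t-1)(t+1)$.
Modulo any other maximal ideal, $C$ is invertible and $w(x)$ is nonzero.
Thus $z$ is unimodular, and $\lambda(z,z)=0$ by \eqref{eq:skew}.
\end{proof}

\subsection{Isometries with rational coefficients}

Let $V$ be a nondegenerate symmetric bilinear space over $\QQ$, and let $\calU(V)$ be the isometry group of $V\otimes\Lambda_\QQ$.
It contains the orthogonal group $O(V)$.
Let $\calN(V)$ be the set of elements $g(1)$, where $g(s)$ is an isometry of $V\otimes\Lambda_{\QQ[s]}$ with $g(0)=\mathrm{id}$.
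This is a normal subgroup of $\calU(V)$.

We use two families of isometries.
If $U\subset V$ is a nondegenerate subspace with orthogonal projection $P$, put
\[
\rho_U=(1-P)+tP.
\]
Next, suppose that $e,f\in V$ are isotropic with $\lambda(e,f)=1$, and let $V'=\{e,f\}^\perp$.
Write vectors as $\alpha e+\beta f+u$ with $u\in V'\otimes\Lambda_\QQ$.
For $y\in V'\otimes\Lambda_\QQ$ and $\theta\in\Lambda_\QQ$ with $\bar\theta=-\theta$, the \textit{Eichler transformation} is
\[
E_{y,\theta}(\alpha e+\beta f+u)=\Bigl(\alpha-\lambda(u,y)-\bigl(\tfrac12\lambda(y,y)+\theta\bigr)\beta\Bigr)e+\beta f+(u+\beta y).
\]
Expanding the pairing shows that it is an isometry.
The family $E_{sy,s\theta}$ shows that it lies in $\calN(V)$.

For positive definite spaces, the next lemma is the classical factorization of paraunitary matrices; see \cite{Vai}.
The Eichler transformations deal with isotropic vectors.

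\begin{lemma}\label{lem:gen}
The group $\calU(V)$ is generated by $\calN(V)$, $O(V)$, and the elements $\rho_U$.
\end{lemma}

\begin{proof}
Let $\calU_0$ be the subgroup that they generate.
We claim that every $z\in V\otimes\Lambda_\QQ$ with $\lambda(z,z)=c\in\QQ\setminus\{0\}$ can be moved into $V$ by an element of $\calU_0$.
Write $z=\sum_{i=a}^bz_it^i$ with $z_a,z_b\neq0$.
We argue by induction on the \textit{width} $b-a$.
If $b=a$, we apply $\rho_V^{-a}$.
Suppose that $b>a$.
The coefficient of $t^{b-a}$ in $\lambda(z,z)$ is $\lambda(z_b,z_a)$, so $z_b$ lies in $W=z_a^\perp\subset V$.

\textit{Case 1: $z_b$ is not in the radical of $W$.}
Then $z_b$ lies in a nondegenerate subspace $U\subset W$ of dimension $1$ or $2$.
We have $Pz_b=z_b$ and $Pz_a=0$.
Hence $\rho_U^{-1}z=(1-P)z+t^{-1}Pz$ has all its exponents in $[a,b-1]$, and the width has decreased.

\textit{Case 2: $z_b$ is in the radical of $W$.}
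This radical is $W\cap\QQ z_a$.
So $e=z_a$ is isotropic and $z_b$ is a multiple of $e$.
Choose $f$ as above, and write $z=\alpha e+\beta f+u$.
All exponents of $\beta$ and $u$ lie in $[a+1,b-1]$.

If $\beta=0$, then $\lambda(u,u)=c$.
For $y=(\bar\alpha/c)u$ we get $E_{y,0}z=u$, which has smaller width.

If $\beta\neq0$, let $a'\leq b'$ be its lowest and highest exponents, and put $d=b'-a'$.
Every Laurent polynomial is congruent modulo $\beta$ to one with exponents in $[a',b'-1]$; when $d=0$, this means congruent to zero.
After applying a suitable $E_{y,0}$, which does not change $\beta$, we may assume that $u$ has exponents in this interval.
Now write $\alpha=q\beta+\alpha_0$, where $\alpha_0$ has exponents in $[a',b'-1]$.
After applying $E_{0,\theta}$ with $\theta=(q-\bar q)/2$, we may also assume that $q=\bar q$.
Then
\[
2q\beta\bar\beta=c-\alpha_0\bar\beta-\bar\alpha_0\beta-\lambda(u,u).
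\]
The right side has exponents in $[-d,d]$, and $\beta\bar\beta$ has highest exponent $d$.
Since $q=\bar q$, it follows that $q$ is constant.
So all exponents of the new vector lie in $[a',b']$, and its width is at most $b-a-2$.
This proves the claim.

We finish by induction on $\dim V$.
Let $g\in\calU(V)$, and choose $v\in V$ with $\lambda(v,v)\neq0$.
By the claim and Witt's theorem, there is $g_0\in\calU_0$ with $g_0gv=v$.
Then $g_0g\in\calU(v^\perp)$, and the generators of this group lie in $\calU_0$.
\end{proof}

\begin{lemma}\label{lem:reduce}
Suppose that $V=H_\QQ\oplus V'$, where $H_\QQ=H\otimes\QQ$, and regard $\calU(H_\QQ)$ as a subgroup of $\calU(V)$.
Then $\calU(V)=\calN(V)\cdot\calU(H_\QQ)$.
\end{lemma}

\begin{proof}
The right side is a subgroup because $\calN(V)$ is normal.
By Lemma~\ref{lem:gen} and the Cartan--Dieudonn\'e theorem, it suffices to show that it contains $\rho_{\QQ v}$ and the reflection in $v$, for each $v\in V$ with $\lambda(v,v)\neq0$.
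Both belong to $\calU(H_\QQ)$ when $v\in H_\QQ$.
So it is enough to move $v$ into $H_\QQ$ by an element of $O(V)\cap\calN(V)$.

Write $v=\alpha e+\beta f+u$, where $e,f$ is the standard basis of $H$.
If $\beta\neq0$, we apply $E_{-u/\beta,0}$.
If $\alpha\neq0$, we do the same with $e$ and $f$ interchanged.
If $\alpha=\beta=0$, we first apply $E_{u,0}$, which changes $\alpha$ to $-\lambda(u,u)\neq0$.
\end{proof}

\subsection{Factorization at a prime}

Let $V_0=H\oplus V_0'$ be a unimodular symmetric bilinear form over $\ZZ$.
Put $V=V_0\otimes\QQ$ and $L=V_0\otimes\Lambda$.
For a prime $p$, let $\Gamma_p$ and $K_p$ be the subgroups of $\calU(V)$ that preserve $L[1/p]$ and $L_{(p)}$, respectively.
We write matrices in a basis of $V_0$.
The inverse of an isometry is its adjoint, and $V_0$ is unimodular.
So an isometry and its inverse have the same denominators.

\begin{proposition}\label{prop:factor}
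For every prime $p$, we have $\calU(V)=\Gamma_pK_p$.
\end{proposition}

\begin{proof}
We first show that $\calN(V)\subset\Gamma_pK_p$.
Let $g(s)$ be an isometry over $\Lambda_{\QQ[s]}$ with $g(0)=\mathrm{id}$.
Let $p^am$ be a common denominator for its coefficients, with $m$ prime to $p$.
Choose an integer $n$ with $n\equiv0\pmod m$ and $n\equiv1\pmod{p^{2a}}$.
The first congruence gives $g(n)\in\Gamma_p$.
The second shows that
\[
g(n)^{-1}g(1)=\mathrm{id}+g(n)^{-1}\bigl(g(1)-g(n)\bigr)
\]
has entries in $\Lambda_{(p)}$.
Hence $g(1)\in\Gamma_pK_p$.

Next we show that $\calU(H_\QQ)\subset\Gamma_pK_p$.
Let $h\in\calU(H_\QQ)$, put $L'=H\otimes\Lambda$, and define
\[
M'=L'[1/p]\cap h(L'_{(p)}).
\]
This module lies between $p^NL'$ and $p^{-N}L'$ for large $N$, so it is finitely generated.
We have $M'_{(p)}=h(L'_{(p)})$, and $M'_{(q)}=L'_{(q)}$ for every prime $q\neq p$.
Every maximal ideal of $\Lambda$ contains a prime number.
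Therefore $M'$ is projective, hence free of rank $2$, and $\lambda$ restricts to a nonsingular $\Lambda$-valued pairing on it.

The lattice $M'(1)$ is indefinite, as seen over $\QQ$, and even, as seen over $\ZZ_{(2)}$.
So $M'(1)\cong H$.
By Proposition~\ref{prop:rank2}, $M'=\gamma L'$ for some $\gamma\in\calU(H_\QQ)$.
Comparing localizations gives $\gamma\in\Gamma_p$ and $\gam^{-1}h\in K_p$, as required.

Finally, let $g\in\calU(V)$.
By Lemma~\ref{lem:reduce} and the previous paragraph, $g=\nu\gamma\kappa$ with $\nu\in\calN(V)$, $\gamma\in\Gamma_p$, and $\kappa\in K_p$.
Since $\gamma^{-1}\nu\gamma\in\calN(V)\subset\Gamma_pK_p$, we obtain $g=\gamma(\gamma^{-1}\nu\gamma)\kappa\in\Gamma_pK_p$.
\end{proof}

\subsection{Definite forms}

Let $M$ be a form over $\Lambda$.
For $n\geq1$, let $Q_n$ be the integral form on $M/(t^n-1)M$ obtained by adding the coefficients of $\lambda$ at all exponents divisible by $n$.
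Let $Q_\infty$ be the integral form on $M$ given by the constant coefficient of $\lambda$.
If $M=M_X$, then $Q_n$ is the intersection form of the $n$-fold cyclic cover of $X$; see \cite{FHMT}.

\begin{lemma}[cf.\ \cite{FHMT,Kaw14}]\label{lem:definite}
If $M$ is positive definite, then so are all $Q_n$ and $Q_\infty$.
If moreover every $Q_n$ with $n<\infty$ has an orthonormal basis, then $M$ is extended.
\end{lemma}

\begin{proof}
Let $G$ be a Gram matrix of size $r\geq1$, with exponents in $[-D,D]$.
For $\zeta$ on the unit circle, the hermitian matrix $G(\zeta)$ is invertible, and it is positive definite at $\zeta=1$.
By continuity and compactness, there is $c>0$ such that all eigenvalues of all $G(\zeta)$ are at least $c$.
For $v=\sum v_it^i$ with $v_i\in\ZZ^r$, Parseval's identity gives $Q_n(v,v)\geq c\sum|v_i|^2$.
Here $i$ ranges over $\ZZ/n$, or over $\ZZ$ when $n=\infty$.
This proves the first assertion.

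For the second, take $n>(D+1)/c$ and a vector $v$ with $Q_n(v,v)=1$.
At most $1/c$ of its coefficients are nonzero, so $D$ cyclically consecutive coefficients vanish.
After multiplying by a power of $t$, we can lift $v$ to a vector of $M$, still denoted by $v$, with exponents in $[0,n-D-1]$.
All exponents of $\lambda(v,v)$ then have absolute value less than $n$, and so $Q_\infty(v,v)=1$.

For $j\neq0$, the vector $t^jv$ also has norm $1$ and is different from $\pm v$.
The Cauchy--Schwarz inequality forces the integer $Q_\infty(v,t^jv)$ to be $0$.
Thus $\lambda(v,v)=1$ and $M=\Lambda v\oplus v^\perp$.
The module $v^\perp$ is free.
It again satisfies the hypothesis, because an orthogonal summand of a lattice with an orthonormal basis has such a basis.
We finish by induction on $r$.
\end{proof}

\begin{proposition}\label{prop:example}
With $\delta=t-t^{-1}$, the matrix
\[
G=\begin{pmatrix}2-\delta^2&7+5\delta\\7-5\delta&25\end{pmatrix}
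\]
defines a positive definite form over $\Lambda$ with no vector $v$ satisfying $Q_\infty(v,v)=1$.
\end{proposition}

\begin{proof}
Since $\bar\delta=-\delta$, the matrix is hermitian.
Its determinant is $1$, and $G(1)$ is positive definite.
For $v=(z,w)$, put $y=25w+(7+5\delta)z$.
Expanding gives $25\lambda(v,v)=y\bar y+z\bar z$.
If $Q_\infty(v,v)=1$, then the coefficients of $y$ and $z$ satisfy
\begin{equation}\label{eq:example}
\sum_i(y_i^2+z_i^2)=25,\qquad y_i\equiv7z_i+5(z_{i-1}-z_{i+1})\pmod{25}.
\end{equation}

Suppose first that every $z_i$ is divisible by $5$.
Then $(y_i,z_i)=5(y_i',z_i')$ with $y_i'\equiv2z_i'\pmod5$.
Each $y_i'^2+z_i'^2$ is divisible by $5$, so the sum in \eqref{eq:example} is divisible by $125$.
This is a contradiction.

Otherwise, let $m$ be the largest index with $z_m\not\equiv0\pmod5$.
Then $y_{m+1}\equiv7z_{m+1}+5z_m\pmod{25}$.
So $(y_{m+1},z_{m+1})$ is nonzero and divisible by $5$, and it contributes at least $25$ to the sum.
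Since also $z_m\neq0$, the sum exceeds $25$, which is again a contradiction.
\end{proof}

\section{Proof of main results}\label{sect:proofs}

We begin with the two algebraic theorems and then deduce the topological ones.

\mainindef*

\begin{proof}
Let $M$ be such a form.
By Proposition~\ref{prop:rank2}, we may assume that its rank is at least $3$.
By the classification of indefinite unimodular lattices~\cite{MH}, the lattice $V_0=M(1)$ has $H$ as an orthogonal summand.
Put $V=V_0\otimes\QQ$ and $L=V_0\otimes\Lambda$.

Proposition~\ref{prop:local} gives $M_{(p)}\cong L_{(p)}$ for every prime $p$.
Using one of these isometries, we regard $M$ as a submodule of $V\otimes\Lambda_\QQ$ that spans it over $\QQ$.
Call a prime $p$ \textit{bad} if $M_{(p)}\neq L_{(p)}$ as submodules.
Only finitely many primes are bad, because $M$ and $L$ are finitely generated.

Let $p$ be bad.
Since $M_{(p)}\cong L_{(p)}$, we have $M_{(p)}=gL_{(p)}$ for some $g\in\calU(V)$.
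By Proposition~\ref{prop:factor}, $g=\gamma\kappa$ with $\gamma\in\Gamma_p$ and $\kappa\in K_p$.
Replace $M$ by the isometric submodule $\gamma^{-1}M$.
Then $p$ is no longer bad.
No new bad prime appears, because $\gamma$ preserves $L_{(q)}$ for all $q\neq p$.
After finitely many such steps,
\[
M=\bigcap_pM_{(p)}=\bigcap_pL_{(p)}=L.\qedhere
\]
\end{proof}

\maindef*

\begin{proof}
Let $M$ be the orthogonal sum of the form in Proposition~\ref{prop:example} and $r-2$ copies of $\langle1\rangle$.
The lattice $M(1)$ has an orthonormal basis, since $G(1)$ is a positive definite unimodular form of rank $2$.
If $M$ were extended, it would therefore be spanned by vectors with $Q_\infty(v,v)=1$.
However, $Q_\infty$ is integral and positive definite, so each such vector lies in a single summand.
By Proposition~\ref{prop:example}, none lies in the first.
\end{proof}

\mainsplit*

\begin{proof}
If the intersection form is indefinite, then $M_X$ is extended by Theorem~\ref{thm:indef}.
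Otherwise $X$ is smoothable, and after reversing the orientation if necessary we may assume that the form is positive definite.
Every finite cyclic cover of $X$ is smoothable.
By Lemma~\ref{lem:definite} and Theorem~\ref{thm:Don}, $M_X$ is again extended.

By Theorem~\ref{thm:FQ}, there is a closed simply connected topological $4$-manifold $Z$ with intersection form $M_X(1)$ and $\mathrm{ks}(Z)=\mathrm{ks}(X)$.
The manifold $Z\#(S^1\times S^3)$ has equivariant intersection form $M_X(1)\otimes\Lambda\cong M_X$ and the same Kirby--Siebenmann invariant as $X$.
Hence it is homeomorphic to $X$.
\end{proof}

By Theorems~\ref{thm:FQ} and \ref{thm:def}, there is a topological $4$-manifold with $\pi_1\cong\ZZ$ and $b_2=2$ that does not split.
So the smooth structure is needed in the next proof, in addition to the constraints on $\pi_1$ and $\chi$.

\maingenus*

\begin{proof}
Suppose that $X$ has a $(g;k_1,k_2,k_3)$-trisection with $g\leq3$.
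By Lemma~\ref{lem:tris}, $b_1(X)+b_2(X)\leq3$.
If some $k_i\geq2$, then Theorem~\ref{thm:MSZ} applies.
We may therefore assume that $k_i\leq1$ for all $i$, so that $\pi_1(X)$ is cyclic.

Suppose that $\pi_1(X)$ is trivial or infinite cyclic.
By Theorem~\ref{thm:split}, $X$ is homeomorphic to $Z$ or $Z\#(S^1\times S^3)$, where $Z$ is simply connected, $b_2(Z)\leq3$, and $\mathrm{ks}(Z)=0$.
A unimodular lattice of rank at most $3$ is diagonal or isomorphic to $H$; see \cite{MH}.
By Theorem~\ref{thm:FQ}, $Z$ is homeomorphic to $S^2\times S^2$ or to a connected sum, possibly empty, of copies of $\pm\CP$.

Suppose that $\pi_1(X)\cong\ZZ/n$ with $n\geq2$.
Then every $k_i$ equals $1$, and $2+b_2(X)=\chi(X)=g-1\leq2$.
Hence $X$ is a rational homology sphere.
Its universal cover is spin, because the Wu formula shows that $w_2(X)$ vanishes on the torsion group $H_2(X;\ZZ)$.
The same is true of $S_n$ and $S_n'$.
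By Theorem~\ref{thm:HK}, it remains only to match the spin condition.

If $n$ is odd, then $H^2(X;\ZZ/2)=0$, so $X$ is spin and is homeomorphic to $S_n$.
If $n$ is even, then both spin structures of $S^1\times S^3$ induce the same framing on the surgery loop.
Thus exactly one of $S_n$ and $S_n'$ is spin, and $X$ is homeomorphic to one of them.

For the converse, $S^1\times S^3$ and $\pm\CP$ have trisections of genus $1$, and $S^2\times S^2$ has one of genus $2$; see \cite{GK}.
Connected sums of these give trisections of genus $b_1+b_2$.
Meier~\cite{Mei} constructed trisections of genus $3$ for $S_n$ and $S_n'$.
\end{proof}

\end{document}
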